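\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Boundary regularity for the Oseen--Frank energy]
{Boundary regularity for minimizers of the \\ Oseen--Frank energy in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it Key words:} liquid crystal; boundary regularity; Rellich estimate; Lipschitz domain.}


\begin{abstract}
Let $u$ minimize the Oseen--Frank energy, with arbitrary positive elastic constants, among the unit vector fields with boundary values $g$ in a bounded Lipschitz domain $\Omega\subset\R^3$. We show that if $g\in W^{1,p}(\partial\Omega)$ for some $p>2$, then $u$ is free of defects in a layer along $\partial\Omega$ and is H\"older continuous up to the boundary. For $g\in W^{1,2}(\partial\Omega)$ we bound the number of Whitney balls needed to cover the defects linearly in terms of $\int_{\partial\Omega}|\nabla_{tan}g|^2$. No monotonicity formula is used.
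\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the question of whether the defects of a nematic liquid crystal in equilibrium can reach the wall of its container. Let $\Omega$ be a bounded Lipschitz domain in $\R^3$ and let $S$ be the unit sphere of $\R^m$, $m\ge 3$. Given $g\in W^{1,2}(\partial\Omega;S)$, we study the minimizers of
\begin{equation}\label{problem}
E(u;\Omega)=\int_\Omega W(u,\nabla u)\,dx,\qquad u\in W^{1,2}(\Omega;S),\quad u=g\ \text{ on }\partial\Omega .
\end{equation}
The integrand is a quadratic form in the gradient,
\begin{equation}\label{form}
W(y,\xi)=A(y)\xi\cdot\xi=a_{ij}^{\alpha\beta}(y)\,\xi_i^\alpha\xi_j^\beta,\qquad a_{ij}^{\alpha\beta}=a_{ji}^{\beta\alpha},
\end{equation}
and for some $\mu>0$,
\begin{equation}\label{ellipticity}
\mu|\xi|^2\le W(y,\xi)\le\mu^{-1}|\xi|^2\qquad\text{for }y\in S,\ \xi\in\R^{m\times3}.
\end{equation}
We call $W$ \emph{admissible} if (\ref{form}) and (\ref{ellipticity}) hold and $A$ is real analytic on $S$. The singular set $\Sing(u)$ consists of the points of $\Omega$ near which $u$ is not real analytic.

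The main example, with $m=3$, is the Oseen--Frank density
\begin{multline}\label{OF}
k_1(\dv u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2\\
+(k_2+k_4)\big\{\tr(\nabla u)^2-(\dv u)^2\big\},
\end{multline}
where $k_1,k_2,k_3>0$ and $k_4\in\R$. The integral of the term in braces depends only on $g$. As in \cite{HKL1}, we may therefore replace $k_2+k_4$ by $\kappa=\min(k_1,k_2,k_3)$ without changing the minimizers. This turns (\ref{OF}) into the admissible integrand
$$
\kappa|\nabla u|^2+(k_1-\kappa)(\dv u)^2+(k_2-\kappa)(u\cdot\curl u)^2+(k_3-\kappa)|u\times\curl u|^2 .
$$

Our principal result is complete regularity at the boundary.

\begin{theorem}\label{main-1}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $W$ be admissible. Suppose that $g\in W^{1,p}(\partial\Omega;S)$ and $\|\nabla_{tan}g\|_{L^p(\partial\Omega)}\le L$, where $p>2$. Then there are positive constants $d_0$, $\gamma$ and $C$, depending only on $\Omega$, $W$, $p$ and $L$, such that every minimizer $u$ of (\ref{problem}) is real analytic in
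$\Omega_{d_0}=\{x\in\Omega:\ \dist(x,\partial\Omega)<d_0\}$
and satisfies
\begin{equation}\label{Holder}
|u(x)-u(y)|\le C|x-y|^\gamma\qquad\text{for }x,y\in\Omega_{d_0}.
\end{equation}
\end{theorem}

If $\partial\Omega$ and $g$ are smooth, the known higher regularity theory (see \cite[Section 5]{HKL1} for (\ref{OF})) then shows that $u$ is smooth up to the boundary in this layer.

We also treat the scale invariant case $p=2$, in which $g$ need not be continuous. Put
$$
I(g)=\int_{\partial\Omega}|\nabla_{tan}g|^2\,d\sigma
$$
if $\partial\Omega$ is connected, and let $I(g)$ be this integral plus $1$ otherwise.

\begin{theorem}\label{main-2}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $W$ be admissible. Let $u$ be a minimizer of (\ref{problem}) with $g\in W^{1,2}(\partial\Omega;S)$. Then $\Sing(u)$ can be covered by $N$ balls $B\big(x_j,\frac12\dist(x_j,\partial\Omega)\big)$ with $x_j\in\Omega$ and
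\begin{equation}\label{linear-law}
N\le C\,I(g),
\end{equation}
where $C$ depends only on $\Omega$ and $W$. In particular $\Sing(u)$ is a compact subset of $\Omega$. If $m=3$ and $W=|\xi|^2$, then $u$ has at most $C\,I(g)$ singular points.
\end{theorem}

For the Dirichlet energy $W=|\xi|^2$ in a smooth domain with smooth data, Schoen and Uhlenbeck proved that minimizers have isolated singularities \cite{SU1} and none near the boundary \cite{SU2}. Complete boundary regularity was also obtained by Jost and Meier \cite{JM} for coefficients of the split form $a_{ij}b^{\alpha\beta}$, and by Hardt and Lin \cite{HL} for the $p$-energy. Almgren and Lieb \cite{AL} bounded the number of singular points of a minimizing harmonic map into $S^2$ by $C\int|\nabla_{tan}g|^2$ in smooth domains; see \cite{MMS} for extensions. All of these results depend on a monotonicity formula for the scaled energy. No such formula is known for (\ref{OF}) with general constants. At a rough Lipschitz boundary the usual formula is not available even for $W=|\xi|^2$.

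For (\ref{OF}), Hardt, Kinderlehrer and Lin \cite{HKL1} showed that a minimizer is regular outside a closed set of one-dimensional Hausdorff measure zero, which is allowed to meet the boundary. In \cite{HKL2} they proved that the interior singular set has dimension less than one. Partial regularity up to the boundary for other anisotropic problems is studied in \cite{CL,KM}. To our knowledge, it has remained open since \cite{HKL1} whether singular points can occur on the boundary, even when $\partial\Omega$ and $g$ are smooth. Theorem \ref{main-1} shows that they cannot, for any values of the elastic constants. In Lipschitz domains both theorems appear to be new for harmonic maps as well. Whether $\Sing(u)$ is finite for general elastic constants (see \cite{Ball}) is a separate question about the interior, and we do not answer it.

Write $x=(x',x_3)$, and let $B'(x',r)$ denote a disc in $\R^2$. For a function $\psi:\R^2\to\R$ with $\|\nabla\psi\|_\infty\le M$, set
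$$
G=\{x:\ x_3>\psi(x')\},\qquad
Z(x,r)=\{y:\ |y'-x'|<r,\ |y_3-x_3|<(M+1)r\}.
$$
Since $\Omega$ is Lipschitz, we can fix $M$, $r_0>0$ and finitely many Cartesian coordinate systems, called charts, with two properties. In each chart $\Omega\cap Z(0,8r_0)=G\cap Z(0,8r_0)$ for such a function $\psi$ with $\psi(0)=0$. Moreover, the balls $B(0,r_0)$ of the charts cover $\partial\Omega$.

Let $P(y)=y/|y|$ and $\widetilde W(y,\xi)=W(P(y),DP(y)\xi)$. The derivative of $W\big(P(u+t\varphi),\nabla P(u+t\varphi)\big)$ at $t=0$ is
\begin{equation}\label{ell}
\ell(u,\varphi)=2A(u)\nabla u\cdot(I-u\otimes u)\nabla\varphi+\widetilde W_y(u,\nabla u)\cdot\varphi ,
\end{equation}
and $|\widetilde W_y(u,\nabla u)|\le C|\nabla u|^2$. Our substitute for monotonicity is the following Rellich estimate. It says that the conormal derivative of a minimizer is square integrable, whatever its singularities may be.

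\begin{theorem}\label{main-3}
Under the assumptions of Theorem \ref{main-2} there is a function $f\in L^2(\partial\Omega;\R^m)$ such that
\begin{equation}\label{conormal}
\int_\Omega\ell(u,\varphi)\,dx=\int_{\partial\Omega}f\cdot\varphi\,d\sigma\qquad\text{for all }\varphi\in C_0^\infty(\R^3;\R^m).
\end{equation}
Furthermore, with $C$ depending only on $\Omega$ and $W$,
\begin{equation}\label{Rellich}
\int_\Omega|\nabla u|^2\,dx+\int_{\partial\Omega}|f|^2\,d\sigma\le C\,I(g).
\end{equation}
\end{theorem}

Theorem \ref{main-3} is proved in Section 2. We translate $u$ into the domain, as Savar\'e \cite{Savare} did for convex functionals. No convexity is available here, so we test minimality with a second variation, placed in the gap that the translation opens.

Our strategy comes from the work of Geng, Shen and Song \cite{GSS} on homogenization in Lipschitz domains in $\R^n$. There, $L^2$ estimates on the boundary give $\nabla u\in L^q$ for some $q>\frac{2n}{n-1}$ when the coefficients are constant. The resulting decay near the boundary is passed to a harder problem by a compactness argument in the style of \cite{AvL}, in which the Lipschitz graph varies along the sequence, and is then iterated. For $n=3$ the exponent $\frac{2n}{n-1}$ equals the dimension, a coincidence familiar from linear elastostatics \cite{DK}. In Section 3 we use the scheme of \cite{GSS} to obtain H\"older estimates at a Lipschitz boundary when the scaled energy is small.

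The same coincidence makes $\int|f|^2d\sigma$ invariant under dilations. A second compactness argument, given in Section 4, shows that a singular point forces $\int(|f|^2+|\nabla_{tan}g|^2)\,d\sigma$ to be bounded below on every nearby piece of the boundary of comparable size. Otherwise a limit would have vanishing Cauchy data and would be constant. The combination of a Pohozaev identity with unique continuation is classical for harmonic maps with constant boundary values \cite{KW}. Theorem \ref{main-2} follows from (\ref{Rellich}) by a counting argument in the spirit of \cite{AL}. Theorem \ref{main-1} is proved in Section 5.

Repeated indices are summed. In the local statements below, constants depend only on $W$ and $M$ unless we say otherwise. A rotation of the coordinates takes an admissible integrand to another one, and only finitely many charts are involved.

\section{Proof of Theorem \ref{main-3}}

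We first fix a local setting. Let $U$ be a ball or a cylinder $Z(x,r)$, let $U'$ be its projection to $\R^2$, and let $g\in W^{1,2}(U';S)$. We regard $g$ also as a function on $U$ that does not depend on $x_3$. A map $u\in W^{1,2}(U;S)$ is a \emph{local minimizer} in $U$, with data $(\psi,g)$, if $u=g$ in $U\setminus G$ and
$$
E(u;U)\le E(v;U)
$$
for every $v\in W^{1,2}(U;S)$ that agrees with $u$ both in $U\setminus G$ and outside a compact subset of $U$. If $U\subset G$, then $g$ plays no role. A minimizer of (\ref{problem}), written in a chart and continued below the graph by its boundary values $g(x')$, is a local minimizer in $Z(0,8r_0)$.

We use the scale invariant quantities
\begin{equation}\label{Theta}
\Theta(x,r)=\frac1r\int_{B(x,r)}|\nabla u|^2\,dy,\qquad
\Gamma(x,r)=\int_{B'(x',r)}|\nabla g|^2\,dy' .
\end{equation}
The first integral is over the whole ball. The part below the graph contributes at most $2\Gamma(x,r)$ to $\Theta(x,r)$.

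The function $\widetilde W$ is smooth in $y\neq0$ and quadratic in $\xi$. Hence, for $v\in W^{1,2}(U;S)$, a Lipschitz function $\varphi$, and $|t|\,\|\varphi\|_\infty\le\frac12$, Taylor's formula gives
\begin{multline}\label{Taylor}
\Big|E\big(P(v+t\varphi);U\big)-E(v;U)-t\int_U\ell(v,\varphi)\,dx\Big|\\
\le Ct^2\int_U\big(|\nabla\varphi|^2+|\varphi|^2|\nabla v|^2\big)\,dx .
\end{multline}
In particular, a local minimizer satisfies
\begin{equation}\label{EL}
\int_U\ell(u,\varphi)\,dx=0\qquad\text{for all }\varphi\in C_0^\infty(U\cap G;\R^m).
\end{equation}

\begin{lemma}\label{local-Rellich}
Let $u$ be a local minimizer in $B(x_0,2r)$, where $x_0\in\partial G$. Then for all $\varphi\in C_0^\infty(B(x_0,r);\R^m)$,
\begin{equation}\label{2.1}
\Big|\int_G\ell(u,\varphi)\,dx\Big|\le C\big\{\Theta(x_0,2r)+\Gamma(x_0,2r)\big\}^{1/2}\|\varphi\|_{L^2(\partial G)} .
\end{equation}
\end{lemma}

\begin{proof}
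Write $U=B(x_0,2r)$, $\Theta=\Theta(x_0,2r)$ and $\Gamma=\Gamma(x_0,2r)$. Choose $\eta\in C_0^\infty(U)$ with $0\le\eta\le1$, $\eta=1$ in $B(x_0,r)$ and $|\nabla\eta|\le C/r$. For small $s>0$ let
$$
u_s(x)=u\big(x-s\eta(x)e_3\big).
$$
The map $x\mapsto x-s\eta(x)e_3$ is a diffeomorphism of $U$ whose derivative differs from the identity by at most $Cs/r$. Since $W$ does not depend on $x$, a change of variables yields
\begin{equation}\label{2.2}
E(u_s;U)\le(1+Cs/r)\,E(u;U)\le E(u;U)+Cs\,\Theta .
\end{equation}
Points are moved downward, so $u_s=g=u$ in $U\setminus G$. In $B(x_0,r)$ we have $u_s(x)=u(x-se_3)$. Thus $u_s=g$ also in the part of $B(x_0,r)$ that lies in the gap
$$
H_s=\{x:\ 0<x_3-\psi(x')<s\}.
$$

Define
$$
\varphi_s(x)=\min\Big\{1,\frac{(x_3-\psi(x'))_+}{s}\Big\}\,\varphi(x-se_3).
$$
This function is Lipschitz and vanishes outside $G$. For small $s$ its support lies in $B(x_0,r)$. In what follows the terms $O(\cdot)$ refer to $s\to0$ and may depend on $u$, $\varphi$, $r$ and the number $\tau$ introduced below. Put $b=\|\varphi\|_{L^2(\partial G)}$. In $H_s$ we have
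$$
|\nabla\varphi_s(x)|\le Cs^{-1}|\varphi(x',\psi(x'))|+O(1),
$$
while $|\nabla\varphi_s|=O(1)$ elsewhere. Therefore
\begin{equation}\label{2.3}
\int_U\big(|\nabla\varphi_s|^2+|\varphi_s|^2|\nabla u_s|^2\big)\,dx\le Cs^{-1}b^2+O(1).
\end{equation}
Above $H_s$, on the support of $\varphi_s$, the pair $(u_s,\varphi_s)$ is a translate of $(u,\varphi)$. Hence
\begin{equation}\label{2.4}
\begin{aligned}
\Big|\int_U\ell(u_s,\varphi_s)\,dx&-\int_G\ell(u,\varphi)\,dx\Big|
=\Big|\int_{H_s\cap U}\ell(g,\varphi_s)\,dx\Big|\\
&\le C\int_{H_s\cap U}\big(|\nabla g||\nabla\varphi_s|+|\nabla g|^2|\varphi_s|\big)\,dx
\le C\,\Gamma^{1/2}b+O(s).
\end{aligned}
\end{equation}

Fix $\tau\in\R$. For small $s$ the map $P(u_s+\tau s\varphi_s)$ is a competitor for $u$. We apply (\ref{Taylor}) with $t=\tau s$ and use (\ref{2.2})--(\ref{2.4}). This gives
$$
0\le Cs\,\Theta+\tau s\int_G\ell(u,\varphi)\,dx+C|\tau|s\,\Gamma^{1/2}b+C\tau^2s\,b^2+O(s^2).
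$$
Divide by $s$ and let $s\to0$. Since $\tau$ may have either sign, we obtain
$$
\Big|\int_G\ell(u,\varphi)\,dx\Big|\le C\big\{\tau^{-1}\Theta+\Gamma^{1/2}b+\tau b^2\big\}
\qquad\text{for all }\tau>0 .
$$
Taking the infimum over $\tau$ proves (\ref{2.1}).
\end{proof}

The next lemma is the projection device of Hardt, Kinderlehrer and Lin \cite{HKL2}. We recall its short proof.

\begin{lemma}\label{projection}
Let $U$ be a bounded Lipschitz domain, $V\subset U$ a measurable set, and $w\in W^{1,2}(U;\R^m)$. There is $\widetilde w\in W^{1,2}(U;S)$ such that $\widetilde w=w$ a.e.\ on $\{|w|=1\}$ and
$$
\int_V|\nabla\widetilde w|^2\,dx\le C_m\int_V|\nabla w|^2\,dx .
$$
If the trace of $w$ takes values in $S$, then $\widetilde w$ has the same trace.
\end{lemma}

\begin{proof}
Since $m\ge3$, the integral $\int_{|z|<1/2}|y-z|^{-2}dz$ is bounded uniformly in $y\in\R^m$. By Fubini's theorem there is $z$ with $|z|<\frac12$ such that $w\ne z$ a.e., the function $|\nabla w|^2|w-z|^{-2}$ is integrable in $U$, and its integral over $V$ is at most $C_m\int_V|\nabla w|^2$. As $\e\to0$, the maps $(w-z)/\max(|w-z|,\e)$ converge weakly in $W^{1,2}(U)$ to $P(w-z)$, and $|\nabla P(w-z)|\le|\nabla w|/|w-z|$. The map $\pi_z(y)=P(y-z)$ is a diffeomorphism of $S$ whose inverse is Lipschitz, uniformly for $|z|<\frac12$. Take $\widetilde w=\pi_z^{-1}\big(P(w-z)\big)$. The claim about traces follows from the same approximation.
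\end{proof}

\begin{proof}[Proof of Theorem \ref{main-3}]
There is an extension $w\in W^{1,2}(\Omega;\R^m)$ of $g$ with $\int_\Omega|\nabla w|^2\le C\,I(g)$. When $\partial\Omega$ is connected, this follows by subtracting the mean of $g$ and using the Poincar\'e inequality on $\partial\Omega$. Comparing $u$ with $\widetilde w$, we get $\int_\Omega|\nabla u|^2\le C\,I(g)$. Consequently $\Theta(0,2r_0)+\Gamma(0,2r_0)\le C\,I(g)$ in every chart. By Lemma \ref{local-Rellich}, the Euler--Lagrange equation in $\Omega$ and a partition of unity,
$$
\Big|\int_\Omega\ell(u,\varphi)\,dx\Big|\le C\,I(g)^{1/2}\|\varphi\|_{L^2(\partial\Omega)}\qquad\text{for all }\varphi\in C_0^\infty(\R^3;\R^m).
$$
The Riesz representation theorem now gives $f$.
\end{proof}

\begin{remark}\label{scaling}
In the same way, every local minimizer in $U$ has a unique conormal derivative $f\in L^2_{loc}(U\cap\partial G)$, defined by
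\begin{equation}\label{local-conormal}
\int_{U\cap G}\ell(u,\varphi)\,dx=\int_{\partial G}f\cdot\varphi\,d\sigma\qquad\text{for }\varphi\in C_0^\infty(U;\R^m).
\end{equation}
The rescaled map $u(x_0+rx)$ is a local minimizer for a graph with the same Lipschitz constant, and its conormal derivative is $rf(x_0+rx)$. As $\partial G$ has dimension two, integrals of $|f|^2$ are unchanged by this rescaling. For $F\subset\R^2$ we write $\Delta(F)=\{(x',\psi(x')):x'\in F\}$.
\end{remark}

\section{Estimates under a smallness condition}

Here we prove that a local minimizer is regular wherever $\Theta$ and $\Gamma$ are small. For (\ref{OF}), in the interior and at a smooth boundary, this is due to Hardt, Kinderlehrer and Lin \cite{HKL1}. We need estimates that are uniform over all Lipschitz graphs, and we begin with a Caccioppoli inequality.

\begin{lemma}\label{Caccioppoli}
Let $u$ be a local minimizer in $B(x,2r)$. Then
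\begin{equation}\label{3.1}
\Theta(x,r)\le\frac{C}{r^3}\int_{B(x,2r)}|u-g|^2\,dy+C\,\Gamma(x,2r).
\end{equation}
If $B(x,2r)\subset G$, then for every constant vector $h\in\R^m$,
\begin{equation}\label{3.2}
\Theta(x,r)\le\frac{C}{r^3}\int_{B(x,2r)}|u-h|^2\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Let $r\le s<t\le2r$ and write $B_t=B(x,t)$. Choose $\eta\in C_0^\infty(B_t)$ with $0\le\eta\le1$, $\eta=1$ in $B_s$ and $|\nabla\eta|\le C/(t-s)$. The function $w=u-\eta(u-g)$ equals $u$ outside $G$ and outside the support of $\eta$. So the map $\widetilde w$ given by Lemma \ref{projection} with $V=B_t$ is a competitor, and
$$
\begin{aligned}
\int_{B_s}|\nabla u|^2&\le C\int_{B_t}|\nabla w|^2\\
&\le C\int_{B_t\setminus B_s}|\nabla u|^2+\frac{C}{(t-s)^2}\int_{B_{2r}}|u-g|^2+Cr\,\Gamma(x,2r).
\end{aligned}
$$
Add $C\int_{B_s}|\nabla u|^2$ to both sides and divide by $C+1$. The coefficient of $\int_{B_t}|\nabla u|^2$ is then less than one, and the standard iteration lemma \cite[Chapter V, Lemma 3.1]{Giaquinta} gives (\ref{3.1}). For (\ref{3.2}) replace $g$ by $h$.
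\end{proof}

We quote two known results. The first is the case $n=3$ of \cite[Lemma 3.3]{GSS}, which rests on the $L^2$ boundary estimates of Gao \cite{Gao}. Its interior case is classical.

\begin{lemma}\label{linear}
Let $\bar A$ be a constant coefficient matrix, acting on functions with values in $\R^{m-1}$, with the symmetry in (\ref{form}) and the bounds (\ref{ellipticity}). Assume that $0\in\partial G$ or $B(0,1)\subset G$. Let $v\in W^{1,2}(B(0,1))$ vanish outside $G$ and satisfy $\dv(\bar A\nabla v)=0$ in $G\cap B(0,1)$. Then
$$
\|\nabla v\|_{L^q(B(0,c_0))}\le C\|\nabla v\|_{L^2(B(0,1))},
$$
where $q>3$, $c_0\in(0,1)$ and $C$ depend only on $m$, $\mu$ and $M$.
\end{lemma}

Define $\lambda>0$ by $3\lambda=2-6/q$. By H\"older's inequality, the function $v$ in Lemma \ref{linear} satisfies
\begin{equation}\label{3.3}
\frac1\rho\int_{B(0,\rho)}|\nabla v|^2\le C\rho^{3\lambda}\int_{B(0,1)}|\nabla v|^2\qquad\text{for }0<\rho\le c_0 .
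\end{equation}

\begin{lemma}\label{analytic}
Let $u\in W^{1,2}(B;S)$ be H\"older continuous in a ball $B$, and suppose that $\int_B\ell(u,\varphi)\,dx=0$ for all $\varphi\in C_0^\infty(B;\R^m)$. Then $u$ is real analytic in $B$. Its $C^2$ norm on a compact subset of $B$ is bounded in terms of that subset, $B$, $W$, the H\"older exponent and norm of $u$, and $\|\nabla u\|_{L^2(B)}$.
\end{lemma}

Indeed, on a small ball we can write $u=\phi(w)$, where $\phi$ is an analytic parametrization of a part of $S$. By approximation the equation holds for bounded test functions in $W^{1,2}_0$, and so for $\varphi=D\phi(w)\zeta$ with $\zeta\in C_0^\infty$. Thus $w$ is a continuous weak solution of the Euler--Lagrange system of a uniformly elliptic quadratic functional with analytic coefficients. Smoothness, with estimates, is proved in \cite[Chapter VI]{Giaquinta}, and analyticity in \cite[Section 6.7]{Morrey}. No minimality is assumed in Lemma \ref{analytic}.

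The proof of the next lemma follows the pattern of \cite[Lemma 5.4]{GSS}.

\begin{lemma}\label{one-step}
There are $\theta\in(0,\frac12)$, $\e_0>0$ and $C_1>0$ with the following property. Let $u$ be a local minimizer in $B(x,r)$ with $\Theta(x,r)\le\e_0$. If $x\in\partial G$, then
\begin{equation}\label{3.4}
\Theta(x,\theta r)\le\theta^{2\lambda}\Theta(x,r)+C_1\Gamma(x,r).
\end{equation}
If $B(x,r)\subset G$, then (\ref{3.4}) holds without the last term.
\end{lemma}

\begin{proof}
We may take $x=0$ and $r=1$. Let $\theta\le c_0/2$ be fixed; its value is chosen at the end. Suppose that the boundary statement fails for all $\e_0$ and $C_1$. Then there are local minimizers $u_k$ in $B_1=B(0,1)$, with data $(\psi_k,g_k)$ and $\psi_k(0)=0$, such that $t_k^2:=\Theta_k(0,1)\to0$ and
\begin{equation}\label{3.5}
\Theta_k(0,\theta)>\theta^{2\lambda}t_k^2+k\,\Gamma_k(0,1).
\end{equation}
The left side is at most $t_k^2/\theta$. Hence $t_k>0$ and $\Gamma_k(0,1)/t_k^2\to0$.

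The functions $v_k=(u_k-g_k)/t_k$ vanish below the graph of $\psi_k$. By the Poincar\'e inequality they are bounded in $W^{1,2}(B_1)$. After passing to a subsequence, we may assume that $\psi_k\to\psi$ locally uniformly, that $v_k\to v$ weakly in $W^{1,2}(B_1)$ and strongly in $L^2(B_1)$, and that $u_k$ converges a.e.\ to a constant $y_0\in S$. Let $G$ be the domain above the graph of $\psi$. Then $v=0$ outside $G$, and $\nabla u_k/t_k\to\nabla v$ weakly in $L^2(B_1)$. In particular $\|\nabla v\|_{L^2(B_1)}\le1$.

From $u_k\cdot\partial_iu_k=0$ we get $y_0\cdot\partial_iv=0$. So $y_0\cdot v$ is constant, and hence zero. Now let $\varphi\in C_0^\infty(G\cap B_1)$ take values in $y_0^\perp$. For large $k$ its support lies above the graph of $\psi_k$. Divide (\ref{EL}) for $u_k$ by $t_k$. The contribution of the last term in (\ref{ell}) is $O(t_k)$, so in the limit
$$
\int_{B_1}A(y_0)\nabla v\cdot\nabla\varphi\,dx=0 .
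$$
Thus $v$, as a function with values in $y_0^\perp$, satisfies the assumptions of Lemma \ref{linear}. By (\ref{3.1}), the Poincar\'e inequality and (\ref{3.3}),
$$
\limsup_{k\to\infty}\frac{\Theta_k(0,\theta)}{t_k^2}\le\frac{C}{\theta^3}\int_{B(0,2\theta)}|v|^2
\le\frac C\theta\int_{B(0,2\theta)}|\nabla v|^2\le C_0\theta^{3\lambda}.
$$
Here $C_0$ depends only on $W$ and $M$. If $\theta$ is chosen so that $C_0\theta^\lambda<1$, this contradicts (\ref{3.5}).

In the interior case let $g_k$ be the mean of $u_k$ over $B_1$, and repeat the argument with $\Gamma_k=0$. Then $v$ has mean zero, which again gives $y_0\cdot v=0$. In the last step use (\ref{3.2}), with $h$ equal to the mean of $u_k$ over $B(0,2\theta)$.
\end{proof}

\begin{theorem}\label{small-energy}
There are positive constants $\e_1$, $\e_2$, $c$ and $C$ such that the following holds for every local minimizer $u$ in $B(x,r)$.

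{\rm(a)} Suppose that $B(x,r)\subset G$ and $\Theta(x,r)\le\e_1$. Then
\begin{equation}\label{3.6}
\Theta(y,\rho)\le C(\rho/r)^{\lambda}\,\Theta(x,r)\qquad\text{for }y\in B(x,r/2),\ 0<\rho\le r/2 .
\end{equation}
Moreover, $u$ is real analytic in $B(x,r/2)$, and $r|\nabla u|+r^2|\nabla^2u|\le C$ in $B(x,r/4)$.

{\rm(b)} Suppose that $x\in\partial G$ and $\Theta(x,r)+\Gamma(x,r)\le\e_2$. Then $u$ is real analytic in $G\cap B(x,cr)$. For all $y\in B(x,cr)$ and $0<\rho\le r/4$,
\begin{equation}\label{3.7}
\Theta(y,\rho)\le C\Big\{\Big(\frac\rho r\Big)^{\lambda}\Theta(x,r)+\sup_{\rho\le t\le r/2}\Big(\frac\rho t\Big)^{\lambda}\Gamma(y,t)\Big\}.
\end{equation}
\end{theorem}

\begin{proof}
(a) Take $\e_1=\e_0/2$. Then $\Theta(y,r/2)\le\e_0$ for $y\in B(x,r/2)$, and (\ref{3.6}) follows by iterating Lemma \ref{one-step}. By Morrey's Dirichlet growth theorem, $u$ is H\"older continuous in $B(x,r/2)$. The remaining assertions follow from Lemma \ref{analytic}.

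(b) Let $c=1/(8M+8)$ and fix $y\in B(x,cr)$. Put $\hat y=(y',\psi(y'))$ and $d=|y-\hat y|$. Then $d\le r/4$ and $B(\hat y,r/2)\subset B(x,r)$. For $0<\rho\le r/2$, let $h(\rho)$ denote the expression in braces in (\ref{3.7}). Observe that $h\le\e_2$ and that $\rho^{-\lambda}h(\rho)$ is nonincreasing.

Let $\rho_j=\theta^jr/2$. Choose $\e_2\le\e_0/2$ so small that $C_1\e_2\le(1-\theta^{2\lambda})\e_0$. By Lemma \ref{one-step} and induction, $\Theta(\hat y,\rho_j)\le\e_0$ for all $j$, and
$$
\Theta(\hat y,\rho_j)\le2\theta^{2\lambda j}\Theta(x,r)+C_1\sum_{i<j}\theta^{2\lambda(j-1-i)}\Gamma(y,\rho_i).
$$
Since $\Gamma(y,\rho_i)\le\theta^{-\lambda(j-i)}h(\rho_j)$, the right side is at most $Ch(\rho_j)$. Hence
\begin{equation}\label{3.8}
\Theta(\hat y,\rho)\le Ch(\rho)\qquad\text{for }0<\rho\le r/2 .
\end{equation}

Let $d_1=d/(M+1)$, so that $B(y,d_1)$ does not meet the graph. If $d_1\le\rho\le r/4$, then $B(y,\rho)\subset B(\hat y,\rho+d)$ and $\rho+d\le C\rho$. So (\ref{3.7}) follows from (\ref{3.8}). If $\rho<d_1$ and $y$ lies below the graph, then $\Theta(y,\rho)\le2\Gamma(y,\rho)\le2h(\rho)$. Finally, let $\rho<d_1$ and $y\in G$. By the first case $\Theta(y,d_1)\le Ch(d_1)\le C\e_2$, and this is at most $\e_1$ after decreasing $\e_2$. Part (a) shows that $u$ is analytic near $y$ and that
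$$
\Theta(y,\rho)\le C(\rho/d_1)^\lambda h(d_1)\le Ch(\rho).\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{main-2}}

The following lemma says that small Cauchy data on one piece of the boundary force the energy to be small in the interior. Nothing is assumed about the size of the data elsewhere. We write $Z_R=Z(0,R)$.

\begin{lemma}\label{compactness}
Let $u_k$ be local minimizers in $Z_R$ with data $(\psi_k,g_k)$ and conormal derivatives $f_k$. Assume that $\psi_k(0)=0$ and that $\psi_k\to\psi$ locally uniformly. Let $D_1\subset D_2\subset B'(0,R)$ be open discs such that
\begin{equation}\label{4.1}
\int_{\Delta_k(D_1)}|f_k|^2\,d\sigma\to0\qquad\text{and}\qquad\int_{D_2}|\nabla g_k|^2\,dx'\to0,
\end{equation}
where $\Delta_k(D_1)$ is the graph of $\psi_k$ over $D_1$. Let $G$ be the domain above the graph of $\psi$, and let
$$
U=(Z_R\cap G)\cup U_2,\qquad U_2=\{x\in Z_R:\ x'\in D_2\}.
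$$
Then $\int_K|\nabla u_k|^2\,dx\to0$ for every compact set $K\subset U$.
\end{lemma}

\begin{proof}
It is enough to prove this along a subsequence of any given subsequence. We may assume that $g_k\to y_0$ in $W^{1,2}(D_2)$, where $y_0\in S$ is constant.

\smallskip
\noindent{\it Step 1. The limit.}
Let $K\subset U$ be compact. Since $U\setminus G\subset U_2$, there is $r_K>0$ such that for $x\in K$ and $r<r_K$ we have $B(x,6r)\subset U$ and one of the following holds:
\begin{itemize}
\item[(i)] $\overline{B(x,2r)}\subset G$;
\item[(ii)] $\overline{B(x,2r)}\not\subset G$ and $B(x,6r)\subset U_2$.
\end{itemize}
In case (i) the ball $B(x,2r)$ lies above the graph of $\psi_k$ for large $k$, and (\ref{3.2}) applies. In case (ii) we use (\ref{3.1}), where $\Gamma_k(x,2r)\to0$. Since $|u_k|=|g_k|=1$, it follows that $u_k$ is bounded in $W^{1,2}_{loc}(U)$. So we may assume that $u_k\to u$ weakly in $W^{1,2}_{loc}(U)$, strongly in $L^2_{loc}(U)$, and a.e. Clearly $u=y_0$ in $U\setminus G$.

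We now let $k\to\infty$ in (\ref{3.1}) and (\ref{3.2}) and apply the Poincar\'e inequality. In case (i) we take for $h$ the mean of $u$ over $B(x,2r)$. In case (ii) we use the fact that $u-y_0$ vanishes on a fixed portion of $B(x,6r)$. The result is
\begin{equation}\label{4.2}
\limsup_{k\to\infty}\int_{B(x,r)}|\nabla u_k|^2\le C\int_{B(x,6r)}|\nabla u|^2\qquad\text{for }x\in K,\ r<r_K .
\end{equation}
Thus it suffices to show that $u\equiv y_0$.

\smallskip
\noindent{\it Step 2. Regular points of the limit.}
Let $X$ be the set of points $x\in U$ at which $r^{-1}\int_{B(x,r)}|\nabla u|^2$ does not tend to zero as $r\to0$. Since $|\nabla u|^2$ is locally integrable, $\mathcal H^1(X)=0$ (see \cite[Chapter IV]{Giaquinta}). Let $U_0$ be the open set of points in $Z_R\cap G$ near which $u_k\to u$ in $C^1$.

If $x\in(Z_R\cap G)\setminus X$, then (\ref{4.2}) provides a radius $r$ such that $\Theta_k(x,r)\le\e_1$ for all large $k$. By Theorem \ref{small-energy}(a), $u_k$ is bounded in $C^2$ near $x$, so $x\in U_0$. Hence $U_0$ is obtained from the connected open set $Z_R\cap G$ by removing a relatively closed set of $\mathcal H^1$ measure zero. It follows that $U_0$ is connected. Passing to the limit in (\ref{EL}) and using Lemma \ref{analytic}, we see that $u$ is real analytic in $U_0$.

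\smallskip
\noindent{\it Step 3. Strong convergence.}
The set $Y=(U\cap\overline G)\setminus U_0$ is relatively closed in $U$ and has Lebesgue measure zero. On compact subsets of $U\setminus Y$ we have $\nabla u_k\to\nabla u$ in $L^2$. This holds in $U_0$ by definition, and below the graph by (\ref{4.1}).

Given a compact set $K\subset U$, cover $K\cap Y$ by balls of a common small radius $r$, centered in $K\cap Y$, whose sixfold enlargements have bounded overlap. By (\ref{4.2}), the upper limit of $\int|\nabla u_k|^2$ over the union of these balls is at most $C$ times the integral of $|\nabla u|^2$ over the $6r$-neighborhood of $K\cap Y$. The latter tends to zero with $r$. Therefore $u_k\to u$ strongly in $W^{1,2}_{loc}(U)$.

\smallskip
\noindent{\it Step 4. Continuation across the boundary.}
The graph of $\psi$ over $D_1$ has positive area, so it contains a point $x\notin X$. Let $x_k=(x',\psi_k(x'))$. By Step 3 and (\ref{4.1}), we can fix $r>0$ so small that $B(x,2r)\subset U$, $B'(x',r)\subset D_1$, and
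$$
\Theta_k(x_k,r)+\Gamma_k(x_k,r)\le\e_2\qquad\text{for all large }k .
$$
Let $B=B(x,cr/2)$, with $c$ as in Theorem \ref{small-energy}. Letting $k\to\infty$ in (\ref{3.7}), we get
$$
\frac1\rho\int_{B(y,\rho)}|\nabla u|^2\le C\Big(\frac\rho r\Big)^{\lambda}\qquad\text{for }y\in B,\ 0<\rho\le r/4 .
$$
So $u$ is H\"older continuous in the full ball $B$.

Let $\varphi\in C_0^\infty(B;\R^m)$, and let $G_k$ be the domain above the graph of $\psi_k$. By (\ref{local-conormal}),
$$
\int_B\ell(u_k,\varphi)\,dx=\int_{\partial G_k}f_k\cdot\varphi\,d\sigma+\int_{B\setminus G_k}\ell(g_k,\varphi)\,dx .
$$
The right side tends to zero by (\ref{4.1}). The left side tends to $\int_B\ell(u,\varphi)\,dx$ by Step 3. Lemma \ref{analytic} now shows that $u$ is real analytic in $B$. Since $u=y_0$ in the part of $B$ below the graph, $u=y_0$ throughout $B$. The ball $B$ meets $U_0$, which is connected. Hence $u=y_0$ in $U_0$, and so a.e.\ in $U$.
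\end{proof}

For a local minimizer and a set $F\subset\R^2$, let
\begin{equation}\label{nu}
\nu(F)=\int_F|\nabla g|^2\,dx'+\int_{\Delta(F)}|f|^2\,d\sigma .
\end{equation}
By Remark \ref{scaling} this measure is scale invariant. To a half-open dyadic square $Q\subset\R^2$ of side $r$ we attach the box
$$
T(Q)=\{y:\ y'\in Q,\ r\le y_3-\psi(y')<2r\}.
$$
The four dyadic squares of side $r/2$ in $Q$ are called its children.

\begin{lemma}\label{lower-bound}
There is $\delta_1>0$ with the following property. Let $Q$ have side $r$ and center $x'$, and let $u$ be a local minimizer in $Z(x,3r)$, where $x=(x',\psi(x'))$. If $T(Q)$ contains a singular point of $u$, then $\nu(Q')\ge\delta_1$ for every child $Q'$ of $Q$.
\end{lemma}

\begin{proof}
Translate and rescale so that $x=0$ and $r=1$. If the lemma is false, there are local minimizers $u_k$ in $Z_3$, singular points $y_k$ in the corresponding boxes, and a child $Q'$ with $\nu_k(Q')\to0$. We may assume that $\psi_k\to\psi$ locally uniformly and $y_k\to y$. Then $y\in Z_3\cap G$. Apply Lemma \ref{compactness}, taking for both $D_1$ and $D_2$ the disc inscribed in $Q'$. It gives $\Theta_k(y_k,\rho)\to0$ for a fixed small $\rho$. By Theorem \ref{small-energy}(a), $y_k$ is not singular for large $k$, a contradiction.
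\end{proof}

\begin{lemma}\label{counting}
Let $\mathcal F$ be a finite family of dyadic squares. Among the children of the members of $\mathcal F$ there are at least $3\,\#\mathcal F$ that are pairwise disjoint.
\end{lemma}

\begin{proof}
There are $4\,\#\mathcal F$ children in all. Call a child free if no member of $\mathcal F$ is a subset of it. Free children are pairwise disjoint. For if one were properly contained in another, the larger one would contain the parent of the smaller.

Let $Q'$ be a child of $Q\in\mathcal F$ that is not free. Choose a maximal member $R$ of $\mathcal F$ with $R\subset Q'$. Then $Q$ is the smallest member of $\mathcal F$ that properly contains $R$. So $R$ determines $Q$, and hence $Q'$. Consequently at most $\#\mathcal F$ children fail to be free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
Fix a chart. Consider the dyadic squares $Q$ of side at most $r_0/2$ that meet $B'(0,r_0)$ and for which $T(Q)$ contains a singular point. For each of them, the cylinder in Lemma \ref{lower-bound} lies in $Z(0,8r_0)$. If $\mathcal F$ is any finite family of such squares, Lemmas \ref{lower-bound} and \ref{counting} and Theorem \ref{main-3} give
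$$
3\delta_1\,\#\mathcal F\le\nu\big(B'(0,2r_0)\big)\le C\,I(g).
$$
So the total number of these squares is at most $C\,I(g)$.

Taken over all charts, the boxes of these squares cover the singular points in $\Omega_d=\{x\in\Omega:\dist(x,\partial\Omega)<d\}$, for some $d>0$ depending only on $\Omega$. The diameter of a box is comparable to its distance from $\partial\Omega$. Hence each box is covered by a bounded number of balls of the form $B(x,\frac12\dist(x,\partial\Omega))$.

The set $\Omega\setminus\Omega_d$ is also covered by a bounded number of such balls. They are needed only if it contains a singular point. In that case Theorem \ref{small-energy}(a) and (\ref{Rellich}) give $\e_1d\le\int_\Omega|\nabla u|^2\le C\,I(g)$. This proves (\ref{linear-law}). Since $\Sing(u)$ is closed in $\Omega$ and is covered by finitely many of these balls, it is compact.

Finally, let $m=3$ and $W=|\xi|^2$. By an interior estimate of Almgren and Lieb \cite[Theorem 2.1]{AL}, there is an absolute constant $c_1>0$ such that distinct singular points $x,y$ satisfy $|x-y|\ge c_1\dist(x,\partial\Omega)$. So each of the $N$ balls contains a bounded number of singular points.
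\end{proof}

\section{Proof of Theorem \ref{main-1}}

It remains to verify the hypothesis of Theorem \ref{small-energy}(b) at every boundary point, at a scale that is bounded below independently of $u$. The bound (\ref{Rellich}) does not prevent $|f|^2$ from concentrating near a point. We therefore use discs that avoid the point. For $x\in\partial G$ let
$$
D(x,r)=B'\big(x'+\tfrac32re_1,\tfrac12r\big)\subset\{y':\ r<|y'-x'|<2r\}.
$$

\begin{lemma}\label{energy-small}
There is $\delta_2>0$ with the following property. Let $u$ be a local minimizer in $Z(x,2r)$, where $x\in\partial G$. If
$$
\Gamma(x,2r)\le\delta_2\qquad\text{and}\qquad\int_{\Delta(D(x,r))}|f|^2\,d\sigma\le\delta_2,
$$
then $\Theta(x,r)+\Gamma(x,r)\le\e_2$.
\end{lemma}

\begin{proof}
We may take $x=0$ and $r=1$. Suppose that $u_k$ is a counterexample for $\delta_2=1/k$. Along a subsequence, $\psi_k$ converges locally uniformly. Apply Lemma \ref{compactness} with $R=2$, $D_1=D(0,1)$ and $D_2=B'(0,2)$. Then $U=Z_2$, which contains the closed unit ball. Hence $\Theta_k(0,1)+\Gamma_k(0,1)\to0$, a contradiction.
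\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
In this proof the constants may also depend on $\Omega$, $p$ and $L$. Let $x\in\partial\Omega$, and work in a chart in which $x\in B(0,r_0)$. By H\"older's inequality,
\begin{equation}\label{5.1}
\Gamma(y,t)\le CL^2\,t^{2-4/p}\qquad\text{for }|y'|<2r_0,\ 0<t\le2r_0 .
\end{equation}
Choose $r_1\le r_0$ so that $CL^2(2r_1)^{2-4/p}\le\delta_2$. By Theorem \ref{main-3}, there is a positive integer $J$, depending only on $\Omega$, $W$, $p$ and $L$, such that
$$
\int_{\partial\Omega}|f|^2\,d\sigma\le J\delta_2 .
$$
The discs $D(x,2^{-j}r_1)$, $1\le j\le J$, are pairwise disjoint. So for one of these radii $r=2^{-j}r_1$ both assumptions of Lemma \ref{energy-small} hold, and $\Theta(x,r)+\Gamma(x,r)\le\e_2$.

By Theorem \ref{small-energy}(b), $u$ is real analytic in $\Omega\cap B(x,cr)$. Let
$$
2\gamma=\min\{\lambda,\,2-4/p\}.
$$
Since $r\ge2^{-J}r_1$, estimates (\ref{3.7}) and (\ref{5.1}) give
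$$
\int_{B(y,\rho)}|\nabla u|^2\le C\rho^{1+2\gamma}\qquad\text{for }y\in B(x,cr),\ 0<\rho\le r/4 ,
$$
where $u$ is continued below the graph as in Section 2. By Morrey's theorem, $u$ satisfies (\ref{Holder}) in $B(x,cr)$.

Set $d_0=c\,2^{-J-1}r_1$. We have shown that for every $x\in\partial\Omega$ the map $u$ is analytic and satisfies (\ref{Holder}) in $\Omega\cap B(x,2d_0)$. Two points of $\Omega_{d_0}$ at distance less than $d_0$ lie in a common ball of this kind. For points farther apart, (\ref{Holder}) follows from $|u|=1$.
\end{proof}

\end{document}
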